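\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\C}{\mathbb C}
\newcommand{\Pl}{\mathbb P^1}
\newcommand{\M}{\overline{\mathcal M}}
\newcommand{\LL}{\mathcal{LL}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\dv}{\operatorname{div}}

\title{Hurwitz numbers, Hodge integrals and wild ramification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

\subsection{Classification of ramified coverings of the line}
Let $F$ be an algebraically closed field of characteristic $p\ge0$. A separable rational function $f$ on a smooth connected projective curve $C$ of genus $g$ over $F$ makes $C$ a ramified covering of the line $\Pl$. We identify two coverings if an isomorphism of the curves takes one function to the other, and we always count a covering with weight $1/\#\Aut(C,f)$. The problem of Hurwitz \cite{H} is to count the coverings that have poles of given orders $k_1,\dots,k_n$ and nondegenerate critical points with given distinct values. Put
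\[
K=k_1+\dots+k_n,\qquad \mu=K+n+2g-2 .
\]

For $F=\C$, Ekedahl, Lando, Shapiro and Vainshtein expressed the answer through the moduli space $\M_{g;n}$ of stable curves. Let $\Lambda$ be the Hodge bundle over this space, let $\psi_i$ be the cotangent classes at the marked points, and set
\[
E_g(k_1,\dots,k_n)=\prod_{i=1}^n\frac{k_i^{k_i}}{k_i!}
\int_{\M_{g;n}}\frac{c(\Lambda^\vee)}{(1-k_1\psi_1)\cdots(1-k_n\psi_n)} .
\]
For $g=0$ and $n\le2$ the integral stands for $K^{n-3}$. By \cite[Theorem~1.1]{ELSV}, the number of complex coverings is
\begin{equation}\label{elsv}
h^{\C}_{g;k_1,\dots,k_n}=\frac{\mu!}{\#\Aut(k_1,\dots,k_n)}\,E_g(k_1,\dots,k_n).
\end{equation}
In this paper we extend \eqref{elsv} to every odd characteristic, for all genera and all orders of the poles, including orders divisible by $p$.

Let $p$ be odd. The number of coverings now depends on the position of the critical values, so we take them general. Moreover, a pole whose order $k$ is divisible by $p$ is \emph{wild}, and it has moduli of its own. We take the wild poles to be as nondegenerate as possible, which means that $df/f$ does not vanish there. In a suitable formal coordinate such a pole has the form
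\begin{equation}\label{normal}
f=\beta x^{-k}(1+x),
\end{equation}
and the constant $\beta\in F^*$ is its only invariant (see Sec.~3.1). Number the poles so that $k_1\le\dots\le k_l$ are the orders divisible by $p$. Then $f$ has $\mu-l$ finite critical points. The \emph{Hurwitz number} $h_{g;k_1,\dots,k_n}$ is the number of coverings with prescribed general critical values and prescribed general invariants of the $l$ wild poles. We also allow $p=0$, in which case $0$ is the only integer divisible by $p$.

The answer is a finite sum of products of the integrals $E_g$, indexed by graphs. A \emph{diagram} is a connected oriented graph with positive integer weights $w(e)$ on its edges, with $n$ numbered outgoing legs of weights $k_1,\dots,k_n$, and with vertices of two kinds. (Legs are not counted as edges.)
\begin{itemize}
\item A \emph{source} $v$ carries a genus $g_v\ge0$. All the edges and legs at $v$ are outgoing, and $\mathbf w_v$ is the list of their weights.
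\item A \emph{junction} is a trivalent vertex at which the total incoming and outgoing weights are equal. The junctions are numbered $1,\dots,m$, and an edge between two junctions goes from the smaller number to the larger one.
\end{itemize}
We require that there be no loops, that the first Betti number plus $\sum g_v$ be equal to $g$, and that for $i\le l$ the $i$th leg be attached to the junction $m-l+i$.

A diagram is \emph{positive} if $m=l$ and no edge has weight divisible by $p$. It is \emph{negative} if $m>l$, exactly one edge has weight divisible by $p$, and this edge ends at the junction~$1$. We put $\operatorname{sgn}\Delta=\pm1$ accordingly.

\begin{theorem}\label{main}
Let $p\ne2$. For all $g\ge0$, $n\ge1$ and all positive integers $k_1,\dots,k_n$,
\begin{equation}\label{mainf}
h_{g;k_1,\dots,k_n}=\frac1{\#\Aut(k_{l+1},\dots,k_n)}
\sum_\Delta\operatorname{sgn}\Delta\;\frac{(\mu-m)!}{\#\Aut\Delta}
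\prod_{\text{\rm edges }e}w(e)\prod_{\text{\rm sources }v}E_{g_v}(\mathbf w_v),
\end{equation}
where $\Delta$ runs over the positive and the negative diagrams, and $m$ is the number of junctions of $\Delta$.
\end{theorem}

If $p=0$ or $p>K$, the only diagram in the sum is a single source, and \eqref{mainf} becomes \eqref{elsv}. With one exception, this is the exact range in which the complex count remains valid (Corollary~\ref{range}). Formula \eqref{elsv} is used in our proof.

In characteristic $2$ nondegenerate critical points do not exist, and every critical point of a general function is wild. We solve the corresponding problem in genus zero for poles of odd orders (Theorem~\ref{two}). Higher genera and poles of even orders in characteristic $2$ are left open.

\subsection{Lyashko--Looijenga mapping}
The classical Lyashko--Looijenga (LL) mapping sends a function to its critical values. We enlarge it by the invariants of the wild points. It is convenient to treat critical points and wild points together, and to allow multiple zeros as well as multiple poles.

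Let $p\ne2$. A \emph{type} consists of a genus $g$, integers $a_1,\dots,a_N$ not divisible by $p$, and $r\ge1$ pairs $(c_j,\sigma_j)$ with $c_j$ divisible by $p$ and $\sigma_j\in\{1,2\}$. They are subject to
\[
\sum a_i+\sum c_j=0,\qquad \sum(\sigma_j-1)=2g-2+N .
\]
We number the pairs so that
\begin{equation}\label{order}
c_1/\sigma_1\ge c_2/\sigma_2\ge\dots\ge c_r/\sigma_r .
\end{equation}
A function of this type is a nonconstant function $f$ on a curve of genus $g$ with distinct marked points $x_i,y_j$ such that, for $\omega=df/f$,
\[
\dv f=\sum a_ix_i+\sum c_jy_j,\qquad \dv\omega=-\sum x_i+\sum(\sigma_j-1)y_j .
\]
We call the $x_i$ \emph{tame points} and the $y_j$ \emph{special points}. A special point with $(c,\sigma)=(0,2)$ is a nondegenerate critical point. One with $c\ne0$ is a wild zero or pole with Swan conductor $\sigma$.

At a special point write $f=f_0x^c+\cdots$ and $\omega=(\omega_0x^{\sigma-1}+\cdots)\,dx$. The \emph{invariant}
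\begin{equation}\label{beta}
\beta=f_0\,\omega_0^{-c/\sigma}
\end{equation}
does not depend on the coordinate $x$. At a critical point it is the critical value. If $\sigma=2$ and $c$ is odd, it is defined only up to sign; let $\varepsilon$ be the number of such points. The LL mapping sends $f$ to $(\beta_1,\dots,\beta_r)$, and $\deg\LL$ is the weighted number of functions in its general fiber.

\begin{lemma}\label{hLL}
Consider the type with $K$ simple zeros, tame poles of orders $k_{l+1},\dots,k_n$, and with $\mu-l$ pairs $(0,2)$ followed by $(-k_1,1),\dots,(-k_l,1)$. For this type
\[
h_{g;k_1,\dots,k_n}=\frac{\deg\LL}{K!\;\#\Aut(k_{l+1},\dots,k_n)} .
\]
\end{lemma}

\begin{proof}
General critical values are nonzero, so the zeros are simple. The special points are told apart by their invariants, and the denominator is the number of ways to number the tame points.
\end{proof}

A \emph{flow graph} of a given type is a connected graph without loops with the vertices $1,\dots,r$ and $N$ numbered legs. Each edge is oriented towards its larger end and has a positive integer weight not divisible by $p$. The $i$th leg has weight $|a_i|$; it is incoming if $a_i>0$ and outgoing if $a_i<0$. The vertex $j$ has valence $\sigma_j+1$, and its outgoing weight minus its incoming weight equals $c_j$. Automorphisms of a flow graph fix the vertices and the legs.

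\begin{theorem}\label{mult}
For $p\ne2$ and for every type,
\[
\deg\LL=2^{\varepsilon}\sum_{\Gamma}\frac1{\#\Aut\Gamma}\prod_{\text{\rm edges }e}w(e),
\]
where $\Gamma$ runs over the flow graphs of this type.
\end{theorem}

Now let $p=2$. Fix odd integers $a_1,\dots,a_{2s+2}$ with zero sum, $s\ge1$. Consider the functions on $\Pl$ with divisor $\sum a_ix_i$ that have $s$ further critical points $z_j$, with expansions
\begin{equation}\label{crit2}
f=b_j(1+u_2\xi^2+u_3\xi^3+\cdots),\qquad u_2u_3\ne0 .
\end{equation}
These are the simple ramification points of \cite{CHT}. The ratio $\gamma_j=u_2^3/u_3^2$ does not depend on the coordinate $\xi$, and the LL mapping sends $f$ to $(b_1,\gamma_1,\dots,b_s,\gamma_s)$.

Take a trivalent tree with $2s+2$ legs, weighted and oriented by the $a_i$ as above. Balancing at the vertices determines the weights and orientations of the edges. If no weight is divisible by $4$, then every vertex lies on exactly one edge of even weight, so there are $s$ such edges. An \emph{admissible tree} is such a tree together with a numbering of its even edges, in which every odd edge leads from an even edge with a smaller number to one with a larger number.

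\begin{theorem}\label{two}
For $p=2$ and $g=0$,
\[
\deg\LL=2^s\sum_T\ \prod_{\text{\rm odd edges }e}w(e),
\]
where $T$ runs over the admissible trees.
\end{theorem}

\subsection{Outline of the proof}
We pass to a valued field, choose the invariants so that $|\beta_1|<\dots<|\beta_r|$, and study the stable reduction of the marked curve. The difficulty is that in characteristic $p$ the function may become inseparable on some components.

We measure inseparability by the norm of $\omega=df/f$ on each component. Suppose that this norm is smaller than $1$ somewhere. On a component where it is least, $\omega$ has multiple poles at all the nodes, and a count of degrees shows that the component carries two special points. But the invariants of two special points on one component are ordered in the same way as the ratios $c/\sigma$, and by \eqref{order} we have chosen the opposite order. Hence the reduction is separable, and its dual graph is a flow graph. Cutting the curve along its nodes, we find the number of functions with a given graph.

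The Hodge integrals arise when the initial part of a graph is contracted to sources. The positive diagrams count too many graphs, and the negative ones remove the excess.

In characteristic $2$ inseparable components do occur. We control them by a maximum principle for a second rational function, built from the second divided derivative of $f$.

\subsection{Previous research}
Formula \eqref{elsv} has been extended to orbifold Hurwitz numbers \cite{JPT}, to completed cycles \cite{DKPS}, to double Hurwitz numbers \cite{BDKLM}, and to families of weighted Hurwitz numbers \cite{ABDKS}. All these results concern characteristic zero. In that case Theorem~\ref{mult} is the tropical formula of Cavalieri, Johnson and Markwig \cite{CJM}, a form of the cut-and-join recursion \cite{H,GJ}.

In characteristic $p$, Grothendieck's specialization theorem shows that the number of tame coverings is at most the complex number, with equality for $p>K$; see \cite[Exp.~XIII]{SGA} and \cite{Fu}. For $p\le K$, particular tame coverings were counted by Wewers \cite{W}, Osserman \cite{O}, and Bouw and Osserman \cite{BO}. It is well known that tame admissible coverings can be smoothed, which gives lower bounds. As explained in \cite{BO}, the obstacle to exact counts is that a covering need not degenerate to an admissible one. Christ, He and Tyomkin \cite{CHT} proved by tropical methods that the spaces of simple coverings are irreducible in every characteristic. Hippold \cite{Hi} studies logarithmic Hurwitz spaces with wild ramification. We know of no earlier solution of Hurwitz's problem in arbitrary degree with wild poles, or in characteristic $2$.

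Several of our tools are borrowed. The norm of $\omega$ is a variant of the different function of Cohen, Temkin and Trushin \cite{CTT}. The reductions of $\omega$ form a twisted differential in the sense of \cite{BCGGM}, and they are analogous to the deformation data of \cite{W}. The gluing in Sec.~4 is formal patching \cite{HS}.

\section{Calculations}

In Secs.~2.1--2.3 the prime $p$ is odd.

\subsection{Comparison with the complex case}
A \emph{cut-and-join graph} for $(g;k_1,\dots,k_n)$ is a connected graph made of $\mu$ junctions, numbered and oriented as in Sec.~1.1, with $K$ unnumbered incoming legs of weight $1$ and numbered outgoing legs of weights $k_i$. Its first Betti number is $g$. Its \emph{mass} is $\prod w(e)$ divided by the number of its automorphisms. Call the graph \emph{regular} if no edge has weight divisible by $p$ and, for $i\le l$, the $i$th outgoing leg is attached to the vertex $\mu-l+i$.

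Lemma~\ref{hLL} and Theorem~\ref{mult}, applied over $\C$ together with \eqref{elsv} and then over $F$, give
\begin{align}
\text{the mass of all the graphs}&=\mu!\,E_g(k_1,\dots,k_n),\label{all}\\
\text{the mass of the regular graphs}&=\#\Aut(k_{l+1},\dots,k_n)\,h_{g;k_1,\dots,k_n}.\label{reg}
\end{align}
For $\mu=0$, that is, for $g=0$ and $K=1$, we admit a single strand of mass $1$.

\begin{corollary}\label{range}
For $K\ge2$,
\[
0<\#\Aut(k_{l+1},\dots,k_n)\,h_{g;k_1,\dots,k_n}\le\mu!\,E_g(k_1,\dots,k_n).
\]
Equality holds if and only if either $K<p$, or $g=0$, $n=1$ and $k_1=p$.
\end{corollary}

\begin{proof}
We first construct a regular graph. Divide $K$ strands of weight $1$ into groups of sizes $k_i$. Consider the move that joins two strands and cuts them apart again. Apply it $n-1$ times to link the groups, and then $g$ more times anywhere. Every $k\ge2$ is a sum of two positive integers prime to $p$, namely $1+(k-1)$ or $2+(k-2)$. Hence each group can be joined into one leg by a tree whose edges have weights prime to $p$. Make the final joins of the wild legs last.

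The upper bound follows from \eqref{all} and \eqref{reg}. Now join the strands successively into weights $2,3,\dots,K$, cut and rejoin $g$ times, and cut into $k_1,\dots,k_n$. This graph has an edge of weight $p$, except in the two listed cases. In these cases all the graphs are regular.
\end{proof}

For example, let $p=3$, $g=1$, $n=1$, $k_1=3$. Formula \eqref{mainf} gives
\[
h_{1;3}=3!\cdot2\,E_0(1)E_1(2)+3!\cdot2\,E_0(1,2)-2!\cdot6\,E_0(3)=1+8-6=3,
\]
while $h^\C_{1;3}=9$. We have omitted a term with the factor $E_1(1)=0$.

\subsection{Wild poles and Virasoro operators}
Take variables $X_i$ indexed by the positive integers prime to $p$, and put $\partial_i=i\,\partial/\partial X_i$. For $k>0$ divisible by $p$, set
\[
W=\frac12\sum_{i,j}\bigl(X_{i+j}\partial_i\partial_j+X_iX_j\partial_{i+j}\bigr),\qquad
L_k=\frac12\sum_{i+j=k}\partial_i\partial_j+\sum_iX_i\partial_{i+k},
\]
where the terms containing an index divisible by $p$ are omitted.

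\begin{corollary}
The number of possibly disconnected coverings with poles of orders $k_1,\dots,k_n$, with $b$ general critical values and with general invariants of the wild poles is the coefficient of $X_{k_{l+1}}\cdots X_{k_n}$ in
\[
L_{k_l}\cdots L_{k_1}W^b\,e^{X_1}.
\]
\end{corollary}

\begin{proof}
Expand the product. Each operator gives a vertex. A derivative $\partial_i$ applied to a variable created by an earlier operator gives an edge of weight $i$ and the factor $i$. We obtain the total mass of the possibly disconnected regular graphs with unnumbered tame legs, and \eqref{reg} applies to each component.
\end{proof}

The operators $L_k$ satisfy the Virasoro relations $[L_k,L_{k'}]=(k-k')L_{k+k'}$. Thus the ordering $k_1\le\dots\le k_l$ in Theorem~\ref{main} cannot be dropped.

\subsection{Coverings of degree $p$}
Put $P(z)=\prod_{|j|<p/2}(z-pj)$.

\begin{theorem}
\[
\sum_{g\ge0}\frac{h_{g;p}}{z^{2g+p-1}}=\frac{p^{p-2}}{P'(z)},\qquad
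\sum_{g\ge0}\frac{h^\C_{g;1^p}-h_{g;1^p}}{z^{2g+2p-1}}=\frac{p^{2p-4}}{P(z)P'(z)} .
\]
\end{theorem}

\begin{proof}
Let $U_b$ and $V_b$ count the complex coverings of degree $p$ with $b$ simple branch points and with one, respectively two, points of total ramification; thus $V_0=1/p$. Only the hook characters of $S_p$ are nonzero on a $p$-cycle. The $i$th hook, $0\le i<p$, has character value $(-1)^i$ and dimension $\binom{p-1}i$, and the sum of the transpositions acts on it by $p(p-1-2i)/2$. The Frobenius formula gives
\[
U=\sum U_bz^{-b-1}=\frac{p^{p-3}}{P},\qquad V=\sum V_bz^{-b-1}=\frac{P'}{p^2P}.
\]
Let $H$ be the first series in the theorem. An edge of weight $p$ carries the whole flow, so it separates the earlier vertices from the later ones. Cutting a graph at its first edge or leg of weight $p$, we get $U=pHV$. In the same way the second series equals $pHU$.
\end{proof}

For $p=3$ we obtain $h_{g;3}=3^g$ and $h_{g;1,1,1}=(3^{g+1}-1)/2$. The latter is the number of connected \'etale cyclic triple coverings of an ordinary curve of genus $g+1$, as one expects from the discriminant double covering.

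For another check take $g=0$, two critical points, and $(a_i)=(p-1,1,1-p,-1)$. Over $\C$ there are two graphs, with edges of weights $p$ and $p-2$. Theorem~\ref{mult} gives $p-2$, in agreement with \cite[Theorem~1.1]{BO}.

\subsection{Characteristic two}
To get Hurwitz numbers from Theorem~\ref{two}, take $K$ simple zeros and divide by $K!\,\#\Aut(k_1,\dots,k_n)$. For rational functions of degrees $2,3,4$ with simple poles we find $1/2$, $4$, $40$. For polynomials of degrees $3,5,7$ we find $1$, $3$, $63$.

\section{Stable reduction of rational functions}

\subsection{Invariants over a valued field}
Let us first justify \eqref{normal}. Choose $x$ with $\omega=(1+\cdots)\,dx$. Then $f=\beta x^{-k}u$ with $u=1+x+\cdots$, and $\beta$ is the invariant \eqref{beta}. The coordinate $x\theta$ brings $f$ to the form \eqref{normal} if $\theta=(u\theta^k-1)/x$. Since $p\ge3$ divides $k$, the right hand side is a contraction of $1+xF[[x]]$, so a solution exists.

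The functions of a given type form an algebraic stack of finite type, and LL is a morphism. Therefore the weighted number of geometric points in its fibers is constant over a dense open set, and this constant does not change when the ground field is extended. Let $\Omega$ be an algebraic closure of $F((t))$, with its absolute value. The tuples of elements of $\Omega^*$ satisfying
\begin{equation}\label{incr}
|\beta_1|<|\beta_2|<\dots<|\beta_r|
\end{equation}
are Zariski dense. To prove Theorem~\ref{mult}, it is therefore enough to count the functions over $\Omega$ for each such tuple.

\subsection{Components and nodes}
In this subsection $p$ is arbitrary. Let $f$ be a separable function on a stable marked smooth curve over $\Omega$, and suppose that all the zeros and poles of $f$ and of $\omega=df/f$ are marked. The marked curve has a stable model $\mathcal C$ over the ring of integers $R$ of a finite extension of $F((t))$. We enlarge $R$ whenever necessary; its residue field is always $F$.

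For a vertex $v$ of the dual graph of the special fiber, let $C_v$ be the normalization of the corresponding component and $g_v$ its genus. Let $\varphi$ be a nonzero rational function or $1$-form. For some constant $\lambda$, the quotient $\varphi/\lambda$ generates the structure sheaf, respectively the relative dualizing sheaf, at the generic point of $C_v$. Put $|\varphi|_v=|\lambda|$, and let $\varphi_v$ be the restriction of $\varphi/\lambda$ to $C_v$. It is defined up to a factor in $F^*$. Away from the nodes, the divisor of $\varphi_v$ is the specialization of the divisor of $\varphi$.

The logarithmic derivative of a unit is regular, so $|\omega|_v\le1$. We call
\[
D(v)=-\log|\omega|_v\ge0
\]
the \emph{depth} of $v$. If $C_v$ contains a tame point, then $D(v)=0$, because the residue of $\omega$ there is a unit.

Consider a node joining $v$ and $v'$, where possibly $v=v'$. Its complete local ring is
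\[
B=R[[x,y]]/(xy-q),\qquad 0<|q|<1,
\]
where $x$ is a coordinate on the branch of $C_v$. The dualizing sheaf is generated by $dx/x=-dy/y$. Suppose that no pole of a function $\varphi$ specializes to the node. Then $\varphi$ is a Laurent series on the annulus $|q|<|x|<1$, and the logarithm of its maximum on a circle is a convex function of $\log|x|$. Hence, if $\varphi_v$ has order $m$ at the node,
\begin{equation}\label{convex}
|\varphi|_{v'}\ge|q|^m|\varphi|_v .
\end{equation}
If $\varphi$ has no zeros on the annulus either, then $\varphi=\lambda x^mu$, where $\lambda$ is a constant and $u$ is a unit of $B$.

\begin{lemma}\label{node}
Let $a$ and $m-1$ be the orders of $f_v$ and $\omega_v$ at a branch of a node.

{\rm 1)} The orders at the other branch are $-a$ and $-m-1$, and
\[
|f|_{v'}=|q|^a|f|_v,\qquad |\omega|_{v'}=|q|^m|\omega|_v .
\]

{\rm 2)} We have $m=0$ if and only if $a$ is not divisible by $p$. In this case $D(v)=D(v')=0$.
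\end{lemma}

\begin{proof}
Write $\omega=\varphi\,dx/x$. Neither $f$ nor $\varphi$ has zeros or poles on the annulus, and the first assertion follows.

Write $f=\lambda x^au$. By successive approximation, the unit $u$ is a product of a constant, a series in $1+xR[[x]]$ and a series in $1+yR[[y]]$. Therefore
\[
\varphi=a+x\varphi_1(x)+y\varphi_2(y),
\]
where $\varphi_1,\varphi_2$ are power series over $R$. If $p$ does not divide $a$, then $\varphi$ is a unit, so $m=0$ and both depths vanish. If $p$ divides $a$, then $a=0$ in $R$, and the Laurent series $\varphi$ has no constant term. It is then not a constant multiple of a unit, so $m\ne0$.
\end{proof}

We call a node \emph{tame} if $m=0$. The lemma shows that if $D(v)>0$, then the poles of $\omega_v$ are exactly the nodes leading to vertices of smaller depth, and all these poles are multiple. The remaining nodes of $C_v$ lead to vertices of greater depth.

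\subsection{Separability of the reduction}
Let again $p\ne2$, and let $f$ be a function of a given type.

\begin{lemma}\label{one}
If $y_j$ specializes to $C_v$, then
\begin{equation}\label{betanorm}
\log|\beta_j|=\log|f|_v+\frac{c_j}{\sigma_j}D(v).
\end{equation}
Under condition \eqref{incr}, each component contains at most one special point.
\end{lemma}

\begin{proof}
Take for $x$ in \eqref{beta} a local equation of the section $y_j$ of $\mathcal C$. No other zero or pole of $f$ or $\omega$ has the same specialization as $y_j$. So $|f_0|=|f|_v$ and $|\omega_0|=|\omega|_v$, which gives \eqref{betanorm}. If $y_i$ and $y_j$ with $i<j$ specialize to $C_v$, then \eqref{order} and $D(v)\ge0$ give $|\beta_i|\ge|\beta_j|$, contrary to \eqref{incr}.
\end{proof}

\begin{theorem}\label{good}
Under condition \eqref{incr}, all the nodes are tame, and each component is a smooth rational curve with exactly one special point. Give the number $j$ to the component containing $y_j$, and the weight $|a|$ to a node at which the reductions of $f$ have orders $\pm a$. Then the dual graph is a flow graph, and $|f|_j=|\beta_j|$.
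\end{theorem}

\begin{proof}
A nonconstant function has a zero and a pole, so there are at least two marked points.

Let $v$ be a vertex of maximal depth, and suppose that $D(v)>0$. Then $C_v$ has no tame points, so it has at most one marked point. Hence the number $\nu$ of branches of nodes on $C_v$ is positive. The form $\omega_v$ has a multiple pole at each of these branches. Its only possible zero is a simple zero at the special point. Thus
\[
2g_v-2\le1-2\nu ,
\]
which forces $g_v=0$ and $\nu=1$. Such a component is unstable. Therefore all the depths vanish, and by Lemma~\ref{node} all the nodes are tame.

Now let $v$ be any vertex, and let $n_v$ be the total number of tame points and branches of nodes on $C_v$. These are the poles of $\omega_v$, and they are simple. So $\omega_v$ has $2g_v-2+n_v$ zeros. If $C_v$ had no special point, this number would be $0$, contrary to stability. Hence $C_v$ contains one special point $y_j$, and
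\[
2g_v-2+n_v=\sigma_j-1\le1 .
\]
We have $n_v\ne0$ since $y_j$ is not the only marked point, and $n_v\ne1$ by the residue theorem. It follows that $g_v=0$ and $n_v=\sigma_j+1$.

By \eqref{betanorm}, $|f|_j=|\beta_j|$. By Lemma~\ref{node}, the norm of $f$ strictly increases across a node, from the branch with a pole to the branch with a zero. So there are no loops, and the pole lies at the smaller end of each edge. The balancing condition says that the divisor of $f_v$ has degree zero.
\end{proof}

\section{The multiplicity of the Lyashko--Looijenga mapping}

\subsection{Cutting and gluing along tame nodes}
We return to the setting of Sec.~3.2, with $p$ arbitrary. Let $h$ be a tame point, or a branch of a tame node, lying on $C_v$, and let $a$ be the order of $f_v$ at $h$. Fix a constant $\lambda_h$ with $|\lambda_h|=|f|_v$.

At a tame point, call a formal coordinate $x$ over $R$ \emph{adapted} if $f=\lambda_hx^a$. At a tame node with branches $h,h'$, call coordinates $x,y$ with $xy=q\in R$ \emph{adapted} if
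\[
f=\lambda_hx^a=\lambda_{h'}y^{-a}.
\]
In this case
\begin{equation}\label{glue}
q^a=\lambda_{h'}/\lambda_h .
\end{equation}
Adapted coordinates exist because the units of the complete local rings have $a$th roots. Indeed, at a node we first multiply $x$ by a unit and $y$ by its inverse to get $f=\lambda_hx^a$, and then rescale $y$ by a constant. Each adapted coordinate is unique up to an $a$th root of unity. So there are $|a|$ choices at a tame point and $a^2$ choices at a node.

\begin{lemma}\label{patch}
The following data are equivalent.

{\rm 1)} A function, a set of tame nodes of its reduction, and adapted coordinates at these nodes.

{\rm 2)} A finite collection of functions, called pieces; a matching, connecting all the pieces, of some of their tame zeros with poles of the same orders; adapted coordinates at the matched points; and, for each matched pair, a solution $q$ of \eqref{glue} with $|q|<1$.

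The special fiber in {\rm 1)} is obtained from the special fibers of the pieces by identifying the matched points. The local expansions of the function at all other marked points are the same in {\rm 1)} and {\rm 2)}.
\end{lemma}

\begin{proof}
Let $\pi$ be a uniformizer of $R$ and $R_i=R/\pi^i$. We use formal patching in the following form; see \cite{HS}. Let $S$ be a finite set of points of a reduced curve $X$ over $F$. A flat deformation of $X$ over $R_i$ is the same as flat deformations of $X\setminus S$ and of the complete local rings at $S$, identified over the punctured formal neighborhoods of $S$. Sections of line bundles are patched in the same way.

The rings $R_i[[x,y]]/(xy-q)$ and $R_i[[x]]\times R_i[[y]]$ have the same punctured spectrum, namely that of $R_i((x))\times R_i((y))$. We may therefore replace either ring by the other, keeping the rest of the curve unchanged, and this is compatible with increasing $i$. By Grothendieck's existence theorem, the resulting formal curves are algebraic. One is stable if and only if the other is, with the sections $x=0$ and $y=0$ marked.

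After multiplying $f$ and all the $\lambda_h$ by a common constant, we may regard $f$ as a section of the line bundle of its horizontal polar divisor. The element $\lambda_hx^a=\lambda_{h'}y^{-a}$ at the node and the pair $(\lambda_hx^a,\lambda_{h'}y^{-a})$ on the two discs agree on the punctured spectrum. So the function is carried from either curve to the other, and it is algebraic by the same theorem.

On the annulus, $f$ and $\omega=a\,dx/x$ have no zeros or poles. On the two discs they have none except at the centers. Nothing else is changed, and the two constructions are mutually inverse.
\end{proof}

\subsection{Functions with a given graph}

\begin{proof}[Proof of Theorem~\ref{mult}]
Fix invariants satisfying \eqref{incr} and a flow graph $\Gamma$. We count the functions with these invariants, together with an isomorphism of their dual graph with $\Gamma$. Cut along all the nodes, taking $\lambda_h=\beta_j$ for the branches at the vertex $j$. By Theorem~\ref{good}, the $j$th piece is a function on $\Pl$ with $\sigma_j+1$ labelled tame points of given orders and one special point.

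If $\sigma_j=1$, place the tame points at $0,\infty$ and the special point at $1$. Then
\[
f=\lambda x^a(x-1)^{c_j},\qquad \omega=a\,\frac{dx}x .
\]
If $\sigma_j=2$, place the tame points at $0,1,\infty$. Then
\[
f=\lambda x^a(x-1)^{a'}(x-y)^{c_j},\qquad \omega=\Bigl(\frac ax+\frac{a'}{x-1}\Bigr)dx .
\]
The special point $y$ must be the zero $a/(a+a')$ of $\omega$. It lies in the prime field and differs from $0,1,\infty$, since $p$ divides none of $a$, $a'$, $a+a'$.

In both cases the marked curve has smooth reduction and no automorphisms, and the invariant is $\lambda$ times an element of $F^*$. So there is exactly one piece with the invariant $\beta_j$, or exactly two if the invariant is defined only up to sign. This gives $2^\varepsilon$ collections of pieces.

For an edge of weight $w$ from $i$ to $j$, equation \eqref{glue} reads $q^w=\beta_i/\beta_j$. It has $w$ distinct solutions, and they satisfy $|q|<1$ because $i<j$. On both sides of Lemma~\ref{patch} there are $\prod w(e)^2$ choices of adapted coordinates. Hence the required count is $2^\varepsilon\prod w(e)$. Forgetting the isomorphism with $\Gamma$ divides the weighted count by $\#\Aut\Gamma$. By Theorem~\ref{good}, summation over $\Gamma$ accounts for every function.
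\end{proof}

\section{Hodge integrals}

\subsection{Contraction of graphs}
Take a cut-and-join graph and a number $m\le\mu$. Contract each connected component of the subgraph spanned by the first $\mu-m$ vertices to a source. The genus of the source is the first Betti number of the component, and the incoming legs of the component are erased. Replace each remaining incoming leg by an edge of weight $1$ issuing from a new source of genus $0$. Renumber the last $m$ vertices by $1,\dots,m$. We call the result the \emph{$m$-contraction} of the graph.

\begin{lemma}\label{contr}
Let $\Delta$ be a diagram with $m$ junctions. The total mass of the cut-and-join graphs whose $m$-contraction is isomorphic to $\Delta$ equals
\[
\frac{(\mu-m)!}{\#\Aut\Delta}\prod_ew(e)\prod_vE_{g_v}(\mathbf w_v).
\]
\end{lemma}

\begin{proof}
Consider a graph together with an isomorphism of its contraction with $\Delta$. This is the same as a cut-and-join graph for $(g_v;\mathbf w_v)$ at each source $v$, together with a shuffle of the vertices of these graphs. Let $\mu_v$ be the number of vertices at $v$, so that $\sum\mu_v=\mu-m$. There are $(\mu-m)!/\prod\mu_v!$ shuffles. By \eqref{all}, the graphs at $v$ have total mass $\mu_v!\,E_{g_v}(\mathbf w_v)$. The remaining edges are those of $\Delta$. Forgetting the isomorphism divides the result by $\#\Aut\Delta$.
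\end{proof}

\subsection{Proof of the main theorem}
Let $\mathcal G$ be the set of cut-and-join graphs with the following two properties: for $i\le l$ the $i$th outgoing leg is attached to the vertex $\mu-l+i$, and no edge of weight divisible by $p$ meets the last $l$ vertices. These are exactly the graphs whose $l$-contraction is a positive diagram. By Lemma~\ref{contr}, the mass of $\mathcal G$ is the positive part of the sum in \eqref{mainf}.

The set $\mathcal G$ contains all the regular graphs. Take a graph in $\mathcal G$ that is not regular, and let $j$ be the last vertex at which an edge of weight divisible by $p$ ends. Then $j\le\mu-l$. The outgoing weights at $j$ are not divisible by $p$: for edges this holds by the choice of $j$, and for legs because the wild legs are attached later. Hence only one edge of weight divisible by $p$ ends at $j$, since two such edges would be joined into a weight divisible by $p$. So the $(\mu-j+1)$-contraction of the graph is a negative diagram.

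Conversely, suppose that the $m$-contraction of a graph is a negative diagram. Then the graph belongs to $\mathcal G$, it is not regular, and its vertex $j$ is $\mu-m+1$. In particular, $m$ is determined by the graph. By Lemma~\ref{contr}, the negative part of the sum in \eqref{mainf} subtracts exactly the mass of the graphs in $\mathcal G$ that are not regular. What remains is the mass of the regular graphs, and Theorem~\ref{main} follows from \eqref{reg}. \qed

\section{Rational functions in characteristic two}

\subsection{The deepest components}
Let $p=2$. By the density argument of Sec.~3.1, it is enough to count the functions of Theorem~\ref{two} over $\Omega$ under the assumptions
\begin{equation}\label{gaps}
\log|\gamma_j|=2\rho>0,\qquad \log|b_{j+1}|-\log|b_j|>2K\rho\qquad\text{for all }j,
\end{equation}
where $K=\deg f$ and $\rho$ is fixed. We mark the points $x_i$ and $z_j$ and use Sec.~3.2. The zeros of $\omega$ are the points $z_j$, and they are double. The dual graph is a tree, all the components are rational, and the orders of the $f_v$ at the nodes are at most $K$ in absolute value.

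Call a vertex $v$ \emph{critical} if some $z_j$ specializes to $C_v$. Then $|b_j|=|f|_v$, so this $j$ is unique.

\begin{lemma}\label{bottom}
Suppose that $D(v)>0$ and that $v$ has no deeper neighbor. Then $v$ is critical, $C_v$ has exactly two nodes, and $\omega_v$ has a double pole at each of them. The orders of $f_v$ at these nodes are $\pm w$ with $w$ even.
\end{lemma}

\begin{proof}
The component has at most one marked point, so it has at least two nodes. The form $\omega_v$ has degree $-2$, a multiple pole at each node, and at most one double zero. This gives the first assertion. The second follows from Lemma~\ref{node}, since $f_v$ has no other zeros or poles.
\end{proof}

\subsection{A maximum principle}
Choose a coordinate $x$ on $\Pl$ with $x_1=\infty$. Define $f^{[2]}$ by $f(x+\xi)=f+f'\xi+f^{[2]}\xi^2+\cdots$, and put
\[
A=\frac{f\,f^{[2]}}{(f')^2},\qquad G(v)=\log|A|_v .
\]
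The function $A$ is unchanged by affine changes of $x$. It is regular at the zeros and poles of $f$, including $\infty$, because their orders are odd. So its only poles are the points $z_j$. There, by \eqref{crit2},
\[
A=u_2u_3^{-2}\xi^{-4}+\cdots,\qquad \xi=x-z_j .
\]

\begin{lemma}\label{A}
{\rm 1)} $G(v)\le2D(v)$. If $D(v)>0$, equality holds if and only if $f_v$ is not a fourth power.

{\rm 2)} If $G(v)>D(v)$, then $A_v/f_v$ is a fourth power.

{\rm 3)} If $v$ is critical, then $3G(v)\ge4D(v)+2\rho$. Equality holds if and only if $A_v$ has a pole of order $4$ at the critical point.
\end{lemma}

\begin{proof}
After an affine change, $x$ restricts to a coordinate on $C_v$, and $|\cdot|_v$ is the Gauss norm. Write
\[
f=F_0+F_1x+F_2x^2+F_3x^3,\qquad F_i\in\Omega(x^4).
\]
Since $1,x,x^2,x^3$ are linearly independent over $F(x^4)$, the norm of any such sum is the maximum of the norms of its coefficients. We have
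\[
f'=F_1+F_3x^2,\qquad f^{[2]}=F_2+F_3x,\qquad D(v)=\log|f/f'|_v .
\]

Thus $G(v)-2D(v)=\log|f^{[2]}/f|_v\le0$. If $D(v)>0$, then $F_1$ and $F_3$ have smaller norms than $f$. In this case equality means $|F_2|_v=|f|_v$, that is, $f_v\notin F(x^4)$. This proves 1).

If $G(v)>D(v)$, then $|f^{[2]}|_v>|f'|_v\ge|F_3|_v$. So $f^{[2]}$ has the same reduction as $F_2$. Since also $(f')^2\in\Omega(x^4)$, we obtain 2).

At a critical vertex $|u_3|=|\omega|_v$, because no other zero or pole of $\omega$ has the same specialization as $z_j$. Hence
\[
3\log|u_2u_3^{-2}|=\log|\gamma_ju_3^{-4}|=2\rho+4D(v).
\]
No pole of $\xi^4A$ has the same specialization as $z_j$. Therefore $|u_2u_3^{-2}|\le|A|_v$, with equality exactly when $A_v$ has a pole of order $4$. This proves 3).
\end{proof}

\begin{lemma}\label{depth}
The maximal depth equals $\rho$. Every critical vertex has this depth, and its number $w$ from Lemma~\ref{bottom} is congruent to $2$ modulo $4$.
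\end{lemma}

\begin{proof}
By assertions 1) and 3) of Lemma~\ref{A}, a critical vertex has depth at least $\rho$. Let $d\ge\rho$ be the maximal depth. By Lemma~\ref{bottom}, it is attained at a critical vertex.

Among the vertices at which $G$ is maximal, choose a vertex $v$ of least depth. Then
\begin{equation}\label{Gmax}
3G(v)\ge4d+2\rho .
\end{equation}
In particular, $G(v)>D(v)$, and $D(v)\ge G(v)/2>0$.

By \eqref{convex} and the maximality of $G(v)$, the function $A_v$ has no poles at the nodes. The form $\omega_v$ on the rational curve $C_v$ has a pole. Every such pole is a node leading to a vertex of smaller depth. By the choice of $v$, the value of $G$ at that vertex is smaller, so \eqref{convex} shows that $A_v$ vanishes at the node.

Thus $A_v$ has a zero, and hence a pole. The pole can only be the specialization of a critical point. Its order is at most $4$, and it is divisible by $4$ by assertion 2). Assertion 3) now gives $3G(v)=4D(v)+2\rho$, and \eqref{Gmax} yields $D(v)=d$.

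So Lemma~\ref{bottom} applies to $v$, and $A_v$ vanishes at both nodes of $C_v$. By assertion 2), the two orders of vanishing are congruent to $\pm w$ modulo $4$. Their sum is at most $\deg A_v=4$, and $w$ is even. Hence $w\equiv2\pmod4$. Then $f_v$ is not a fourth power, so $G(v)=2d$, and therefore $d=\rho$.

Every critical vertex now has depth $\rho$, and assertions 1) and 3) force $G=2\rho$ there. So the reduction of $f$ at this vertex is not a fourth power, that is, $w\equiv2\pmod4$.
\end{proof}

\subsection{Proof of Theorem~\ref{two}}
We first determine the dual graph. Along an edge that changes the depth, Lemma~\ref{node} shows that $\log|f|$ changes by at most $K$ times the change of depth. Suppose that a vertex has two deeper neighbors. Going deeper from each of them for as long as possible, we reach two critical vertices, which are distinct because the graph is a tree. The values of $\log|f|$ at these vertices differ by at most $2K\rho$, contrary to \eqref{gaps}. So each vertex has at most one deeper neighbor.

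Suppose that there are noncritical vertices of positive depth, and let $v$ be the deepest of them. By Lemma~\ref{bottom} it has a deeper neighbor, which must be critical. By Lemma~\ref{node}, $\omega_v$ has order $0$ at the corresponding node. By stability $C_v$ has at least two other nodes, and these are multiple poles. So $\omega_v$ has no zeros and has degree at most $-4$, which is impossible.

Hence a noncritical vertex $v$ has depth $0$. Each of its nodes is either tame or leads to a critical vertex, and in the second case $\omega_v$ has order $0$ there. So $\omega_v$ has no zeros and exactly two simple poles. By stability, $v$ has exactly one critical neighbor.

Thus the tame nodes divide the special fiber into $s$ chains of three lines, with $z_j$ on the middle line of the $j$th chain. Erasing the critical vertices, we get a trivalent tree $T$ with numbered even edges of weights $w_j\equiv2\pmod4$. At the two ends of the $j$th even edge,
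\begin{equation}\label{ends}
\log|f|_v=\log|b_j|\pm w_j\rho .
\end{equation}
The norm of $f$ increases along each oriented edge, so \eqref{gaps} shows that $T$ is admissible.

Now fix an admissible tree $T$, choose constants $\lambda_h$ with the norms \eqref{ends}, and cut along the odd edges. The $j$th piece has four tame points and the invariants $(b_j,\gamma_j)$, and its reduction separates the four points into two prescribed pairs. Place these pairs at $0,\epsilon^2$ and at $1,\infty$, where $0<|\epsilon|<1$. Then
\[
f=\lambda x^a(x+\epsilon^2)^{a'}(x+1)^{a''},\qquad
\omega=\frac{(x+\epsilon)^2\,dx}{x(x+\epsilon^2)(x+1)} .
\]
Here $a+a'=\pm w_j$, so $a\equiv a'\pmod4$. The substitution $x=\epsilon+\epsilon(1+\epsilon)\xi$ gives
\[
f/f(\epsilon)=\bigl(1+(1+\epsilon)\xi\bigr)^a(1+\xi)^{a'}(1+\epsilon\xi)^{a''},
\]
whence
\[
u_2=1+\epsilon+\delta\epsilon^2,\qquad u_3=\epsilon(1+\epsilon),
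\]
with $\delta=1$ if $a\equiv a''\pmod4$ and $\delta=0$ otherwise.

The polynomial $u_3^2+\gamma_j^{-1}u_2^3$ in $\epsilon$ reduces to $\epsilon^2(1+\epsilon)^2$. So it has two roots in the disc $|\epsilon|<1$. They are nonzero, and they are distinct because the derivative $\gamma_j^{-1}u_2^2$ does not vanish in the disc. The value $b_j$ then determines $\lambda$. Hence there are exactly two choices for each piece. By the first part of the proof, applied with $s=1$, each of them reduces to a chain of three lines with the norms \eqref{ends}.

For an odd edge $e$, equation \eqref{glue} has $w(e)$ solutions. They satisfy $|q|<1$ by \eqref{gaps} and the admissibility of $T$. As in Sec.~4.2, Lemma~\ref{patch} shows that exactly $2^s\prod w(e)$ functions have the tree $T$, the product being over the odd edges. A trivalent tree with numbered legs has no automorphisms, and summation over $T$ completes the proof. \qed

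\end{document}
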